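\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\e}{\epsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Hyperbolic lattices and absence of eigenvalues]{Non-uniform hyperbolic lattices\\ and the absence of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}\small
\textsc{R\'esum\'e.} Soit $\G$ un r\'eseau arithm\'etique non uniforme d'isom\'etries de $\Hy^n$, $n\ge3$. Nous d\'emontrons qu'un op\'erateur de Schr\"odinger \`a potentiel born\'e et $\G$-p\'eriodique n'a aucune fonction propre de carr\'e int\'egrable. Cela reste vrai pour toute m\'etrique p\'eriodique qui est hyperbolique dans les pointes.

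\medskip
\noindent\textsc{Abstract.} Let $\G$ be a non-uniform arithmetic lattice of isometries of $\Hy^n$, $n\ge3$. We prove that a Schr\"odinger operator on $\Hy^n$ with a bounded $\G$-periodic potential has no square integrable eigenfunction. This remains true for every periodic metric that is hyperbolic in the cusps.
\end{quote}

\section{Introduction}

Thomas \cite{thomas} proved that a Schr\"odinger operator with a periodic potential on Euclidean space has no eigenvalues. He twisted the operator by a character of the period lattice and continued analytically to characters that are far from unitary, where the twisted operator is invertible.

The question makes sense on any periodic manifold. Let $X$ be a complete non-compact Riemannian manifold and $\G$ a discrete group of isometries whose quotient has finite volume. For a bounded real $\G$-invariant function $V$ set
\[
H=-\Delta+V .
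\]
Can $H$ have an eigenfunction in $L^2(X)$? For compact quotients the problem goes back to Sunada. The answer depends on the geometry, since examples with eigenfunctions can be built from bundles with compact fibres \cite{kos,kobayashi}. For Hadamard manifolds, eigenvalues of the Laplacian have been excluded by Rellich identities, see Xavier \cite{xavier} and Donnelly and Garofalo \cite{dg}. In this way Ballmann, Mukherjee and Polymerakis \cite{bmp} treated the homogeneous ones and the negatively curved asymptotically harmonic ones. The sign conditions in such identities need not survive a periodic perturbation.

Much less is known for periodic potentials on hyperbolic space. Hippi, Lequen, Mikkelsen, Sahlsten and Uebersch\"ar \cite{hlmsu} point out that the basic spectral questions are largely open even for small bumps placed along an orbit in the hyperbolic plane. For graphs there is the labeling method of Bordenave, Sen and Vir\'ag \cite{bsv}, with which Nachmias \cite{nachmias} recently showed that regular hyperbolic tilings have no $\ell^2$ eigenfunctions.

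We settle the problem for non-uniform arithmetic lattices in every dimension $n\ge 3$.

\begin{theorem}\label{main}
Let $n\ge3$ and let $\G$ be a non-uniform lattice of isometries of $\Hy^n$. If $n\ge4$, assume that $\G$ is arithmetic. Let $g$ be a smooth $\G$-invariant Riemannian metric on $\Hy^n$ that equals the hyperbolic metric outside a set that is compact modulo $\G$. Then, for every bounded measurable real $\G$-invariant $V$, the operator $-\Delta_g+V$ on $L^2(\Hy^n,g)$ has no eigenvalues.
\end{theorem}

There is no condition on the energy or on the curvature of $g$. The potential need not be small, and it need not have a limit in the cusps. Theorem \ref{main} is a case of a result in which the compact part is arbitrary.

\begin{theorem}\label{general}
Let $M$ be a connected Riemannian manifold without boundary, of dimension $n\ge3$, that is the union of a compact set and $h\ge1$ cusps $(\R^{n-1}/\Lambda_j)\times[1,\infty)$ with metric $y^{-2}(dx^2+dy^2)$. Let $X\to M$ be a connected normal covering with group $\G$. Assume that the lattices $\Lambda_j$ inject into $\G$, and that
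\begin{itemize}
\item[(H1)] $\gamma\Lambda_i\gamma^{-1}\cap\Lambda_j$ is trivial, unless $i=j$ and $\gamma\in\Lambda_j$;
\item[(H2)] each restriction map $\Hom(\G,\R)\to\Hom(\Lambda_j,\R)$ is onto.
\end{itemize}
Then, for every bounded measurable real $V$ on $M$, the operator $H=-\Delta+V$ on $L^2(X)$ has no eigenvalues.
\end{theorem}

We do not treat cocompact lattices, and we make no claim about singular continuous spectrum.

Thomas's estimate is not available for a general metric, and we use only characters close to the trivial one. In a horoball a solution splits into Bloch waves, each with an exponential rate of decay. We show that the sum of these rates, counted with von Neumann dimension, is a superharmonic function of the twisting parameter (Section \ref{sectiontwist}). An eigenspace fills almost all the room available over a small set of frequencies (Section \ref{sectionsmall}). It is then forced to follow the larger of two rates through a crossing, and there the larger rate is strictly subharmonic (Section \ref{sectionrates}).

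Several tools are borrowed. The conjugation by $\exp(ia\int\alpha)$, which turns the twisted operators into a polynomial family on one space, is used as in Phillips and Sarnak \cite{ps} and Petridis and Risager \cite[Section 2]{pr}. The behaviour of von Neumann dimension under twisting was studied for matrices over group rings by L\"uck \cite{lucktwist}, and the subharmonicity of the logarithm of the determinant is due to Brown \cite{brown}. Lemmas \ref{fibre} and \ref{carleman} are of Agmon--Nirenberg type \cite{an}. The use of (H1) in Lemma \ref{full} follows an idea of Popa \cite{popa}.

\section{Twisted solutions}

We work in the setting of Theorem \ref{general} and fix $\lambda\in\R$. Put $m=n-1\ge2$ and $q=(n-2)/2$. Extend $y$ to a smooth positive function on $M$ that is less than $1$ off the cusps, and let $X_Y=\{y\le Y\}\subset X$. Above the $j$-th cusp lie horoballs $\R^m\times[1,\infty)$, indexed by $\G/\Lambda_j$.

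For Hilbert $\G$-modules, $\dim$ and $\tr$ denote the von Neumann dimension and trace, see \cite[Chapter 1]{luck}. Subspaces of modules are closed and invariant, and maps are bounded and equivariant. The rank of a map is the dimension of the closure of its range.

Let $\phi\in\Hom(\G,\R)$. On $\Lambda_j$ it is the scalar product with a vector $c_j\in\R^m$. Choose a smooth closed real $1$-form $\alpha$ on $M$ with periods $\phi$ that equals $c_j\cdot dx$ in the $j$-th cusp, and let $\psi$ be a primitive of $\alpha$ on $X$. For $a\in\C$, $|a|\le1$, define
\[
A(a)=y^{-q-2}e^{-ia\psi}(H-\lambda)e^{ia\psi}y^{q}.
\]
This is a polynomial in $a$ whose coefficients are $\G$-invariant operators. In a horoball
\[
A(a)=-\partial_y^2+(-i\nabla_x+ac_j)^2+W,\qquad W=y^{-2}\bigl(q(q+1)+V-\lambda\bigr)=O(y^{-2}).
\]

Let $\Lambda_j^*=\{\kappa:\kappa\cdot\Lambda_j\subset2\pi\mathbb Z\}$. Let $\Xi$ be the disjoint union of the tori $\R^m/\Lambda_j^*$, each with its Haar probability measure. We write $|\Theta|$ for the measure of $\Theta\subset\Xi$, and $\xi+c$ for the translate of $\xi$ by $c_j$ in its own torus. In each horoball the Fourier transform in $x$ splits a function $w$ into \emph{fibres}
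\[
w_\xi(y)=(\hat w(k,y))_{k\in\xi}\in\ell^2(\xi).
\]
Since $W$ is periodic, $A(a)$ acts on each fibre separately, by
\[
A_\xi(a)=-\partial_y^2+\mu^2+W .
\]
Here $\mu^2$ is diagonal, with entries $\mu_k^2=(k+ac_j)\cdot(k+ac_j)$. We take $\Re\mu_k\ge0$ and call the numbers $\pm\Re\mu_k$, $k\in\xi$, the \emph{exponents} of $(\xi,a)$. They are counted with multiplicity. Separating real and imaginary parts, we find
\begin{equation}\label{zero}
\Re\mu_k=0\quad\Longrightarrow\quad (k+c_j\Re a)\cdot c_j=0\ \text{ and }\ |k|\le|a||c_j|.
\end{equation}

A real number is \emph{$\eta$-regular} for $(\xi,a)$ if its distance to the exponents is at least $\eta$. A \emph{weight} is a bounded measurable function $r:\Xi\to\R$. It is \emph{regular at $a$} if there is an $\eta>0$ such that $r(\xi)$ is $\eta$-regular for all $\xi$. In each argument the weights take values in a fixed bounded interval, and constants may depend on this interval and on $\phi$. The exponents in such an interval are bounded in number and uniformly continuous in $a$. Hence regularity is an open condition in $a$. By the pigeonhole principle there is a $\delta_0>0$ such that, given $r$ and $a_0$,
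\begin{equation}\label{pigeon}
\text{some weight $\tilde r$ with $r\le\tilde r\le r+1$ is regular for all $|a-a_0|\le\delta_0$.}
\end{equation}

We write $H^2$ for the flat Sobolev space in a horoball, and also for its fibres. For $r\in\R$ let $L_r$ be the space of solutions of $A_\xi(a)w=0$ on $[Y,\infty)$ for which $\norm{e^{r(y-Y)}w}_{H^2}$ is finite. Let $L_r^0$ be the same space with $W$ replaced by $0$.

\begin{lemma}\label{fibre}
Let $r<r'$ be $\eta$-regular for $(\xi,a)$. The following hold for $Y\ge Y_0(\eta)$, with constants depending only on $\eta$.
\begin{enumerate}
\item If $f\in e^{-ry}H^2$ is supported in $y\ge Y$, then $\norm{e^{ry}f}_{H^2}\ll\norm{e^{ry}A_\xi(a)f}_{L^2}$.
\item There is an isomorphism $L_r\to L_r^0$ that differs from the identity by $O(Y^{-2})$.
\item The codimension of $L_{r'}$ in $L_r$ is the number of exponents in $(r,r')$.
\end{enumerate}
\end{lemma}

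\begin{proof}
After conjugation by $e^{ry}$ and a Fourier transform in $y$, the operator $-\partial_y^2+\mu^2$ becomes multiplication by $(\mu_k+r-i\sigma)(\mu_k-r+i\sigma)$. The modulus of this symbol is $\gg_\eta1+\sigma^2+|k|^2$. So the operator has a bounded inverse $G_r:e^{-ry}L^2\to e^{-ry}H^2$ on the whole line. Since $W=O(Y^{-2})$ for $y\ge Y$, we get (i). The map in (ii) is $w\mapsto w+G_r(1_{y\ge Y}Ww)$, and it is inverted by a Neumann series.

For $W=0$, (iii) follows by solving the equation for each $k$. Moreover, the inclusion $L^0_{r'}\to L^0_r$ is bounded below independently of $Y$, by (i) applied to a cut-off of the solution. Under the isomorphisms of (ii), the inclusion $L_{r'}\to L_r$ becomes a perturbation of this inclusion of size $O(Y^{-2})$. Its range therefore has the same codimension.
\end{proof}

The \emph{decay rate} of a solution of $A_\xi(a)w=0$ is the supremum of the $r$ with $e^{ry}w\in H^2$. By (iii), a finite decay rate is an exponent.

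\begin{lemma}\label{carleman}
A solution of $A_\xi(0)w=0$ on $[1,\infty)$ with decay rate $+\infty$ vanishes for $y\ge3$.
\end{lemma}

\begin{proof}
Let $p(y)=y-\sqrt y$ and $v=e^{\tau p}\chi w$, where $\chi(y)$ vanishes near $1$ and equals $1$ for $y\ge2$. The operator $e^{\tau p}(\partial_y^2-\mu^2)e^{-\tau p}$ has symmetric part $\partial_y^2+\tau^2p'^2-\mu^2$ and skew part $-2\tau p'\partial_y-\tau p''$. Computing their commutator gives, for large $\tau$,
\begin{align*}
\norm{e^{\tau p}(\partial_y^2-\mu^2)\chi w}^2&\ge\int 4\tau p''|v'|^2+(4\tau^3p'^2p''-\tau p'''')|v|^2\,dy\\
&\gg\tau^3\int y^{-3/2}|v|^2\,dy .
\end{align*}
The left side is $\ll_w e^{2\tau p(2)}+\int y^{-4}|v|^2\,dy$. We absorb the last term and let $\tau\to\infty$.
\end{proof}

We now pass to $X$. For a weight $r$, let $S(r,a)$ be the space of solutions of $A(a)w=0$ on $X$ such that $w\in H^2(X_Y)$ for every $Y$ and, in each horoball, $w_\xi$ has decay rate greater than $r(\xi)$ for almost all $\xi$.

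Let $\cH_r$ be the Hilbert $\G$-module with norm
\[
\norm{w}_r^2=\norm{w}^2_{H^2(X_2)}+\sum_{\text{horoballs}}\int\norm{e^{r(\xi)y}w_\xi}_{H^2}^2\,d\xi ,
\]
and define $\cH_r'$ in the same way with $L^2$ in place of $H^2$. Then $A(a):\cH_r\to\cH_r'$ is bounded. Suppose that $r$ is regular at $a$. Lemma \ref{fibre}(i), applied in each fibre to a cut-off of $w$, shows that $S(r,a)$ is the kernel of this map. Together with the interior elliptic estimate it also gives, for some $Y$ and $C$,
\begin{equation}\label{fredholm}
\norm{w}_r\le C\norm{A(a)w}_{\cH_r'}+C\norm{w}_{L^2(X_Y)},\qquad w\in\cH_r .
\end{equation}
Let $P$ be the spectral projection of $A(a)^*A(a)$ for $[0,(2C)^{-2}]$. Restriction to $X_Y$ maps $P\cH_r$ isomorphically onto a subspace of $L^2(X_Y)$ on which the Dirichlet integral is a bounded form. Since $X_Y$ is cocompact, the spectral projections of its Neumann Laplacian for bounded intervals have finite trace. Hence
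\begin{equation}\label{finite}
\dim P\cH_r<\infty .
\end{equation}

For an arbitrary weight $r$, choose a weight $r_0\le r$ that is regular at $a$. The fibrewise estimate shows that $S(r,a)$ is a closed subspace of $S(r_0,a)$. We put
\[
N(r,a)=\dim S(r,a)<\infty .
\]
By unique continuation \cite{aronszajn}, restriction to $L^2(X_2)$ is injective on $S(r,a)$. So $N(r,a)$ is the rank of this restriction, and it does not depend on $r_0$. For real $a$, multiplication by $e^{ia\psi}$ is unitary on $L^2(X_2)$. It takes invariant subspaces to invariant subspaces of the same dimension, and it shifts frequencies by $ac$. Therefore
\begin{equation}\label{gauge}
N(r,a)=N\bigl(r(\,\cdot-ac),0\bigr),\qquad a\in\R .
\end{equation}

\begin{lemma}\label{count}
Let $r\le r'$ be weights and let $\nu(\xi)$ be the number of exponents of $(\xi,a)$ in $(r(\xi),r'(\xi)]$. There is a map
\[
\cJ:S(r,a)\to\bigoplus_j\ell^2(\G/\Lambda_j)\otimes\int^\oplus_{\R^m/\Lambda_j^*}\C^{\nu(\xi)}\,d\xi
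\]
such that, for measurable $\Theta\subset\Xi$, the kernel of $1_\Theta\cJ$ is $S(r+(r'-r)1_\Theta,a)$. In particular
\begin{equation}\label{lipschitz}
0\le N(r,a)-N(r',a)\le\int_\Xi\nu(\xi)\,d\xi .
\end{equation}
\end{lemma}

\begin{proof}
Increase $r(\xi)$ and $r'(\xi)$ slightly, without reaching a new exponent. They become $\eta(\xi)$-regular, and the spaces in the statement do not change. Take $Y=Y_0(\eta(\xi))$ and project $w_\xi$ onto $L_{r(\xi)}\ominus L_{r'(\xi)}\cong\C^{\nu(\xi)}$. These spaces depend measurably on $\xi$, by the Neumann series in Lemma \ref{fibre}. By part (i) of that lemma, the projection is bounded by a constant $C(\xi)$ times the norm of $w_\xi$ in the fibre of $\cH_{r_0}$. Dividing by $C(\xi)$ gives $\cJ$. Its target is induced from modules over the $\Lambda_j$, and has dimension $\int\nu$.
\end{proof}

Thus a change of the weight on a set of measure $\e$ changes $N$ by $O(\e)$. We set
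\[
E=S(0,0),\qquad d=\dim E .
\]
This space does not depend on $\phi$. If $u\in L^2(X)$ and $Hu=\lambda u$, then the fibres of $y^{-q}u$ have non-negative decay rates. For $a=0$ the number $0$ is an exponent only at the origins of the tori, so $y^{-q}u\in E$. To prove Theorem \ref{general} it suffices to show that $E=0$.

\section{Dependence on the twist}\label{sectiontwist}

\begin{lemma}\label{subharmonic}
Let $F(a)$ be a holomorphic family of maps defined on a module of finite dimension. For $\e>0$ the function $\tr\log(F(a)^*F(a)+\e)$ is subharmonic.
\end{lemma}

\begin{proof}
Replace $F$ by the column $(F,\sqrt\e)$, and put $G=F^*F$. Then
\[
\partial_{\bar a}\partial_a\tr\log G=\tr\bigl(G^{-1}F'^*(1-FG^{-1}F^*)F'\bigr)\ge0,
\]
since $FG^{-1}F^*$ is an orthogonal projection.
\end{proof}

Let $r$ be regular at some point, and let $P$ be the projection in \eqref{finite} for that point. For $a$ in a small disc around the point, the restriction of $A(a)$ to $(1-P)\cH_r$ has a holomorphic left inverse $G(a)$. On the finite-dimensional module $P\cH_r$ define
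\begin{equation}\label{reduction}
J(a)=1-G(a)A(a),\qquad A_0(a)=A(a)J(a).
\end{equation}
Then $J(a)$ maps $\ker A_0(a)$ isomorphically onto $S(r,a)$, with inverse $P$.

\begin{proposition}\label{constant}
Let $r$ be regular at every point of a connected open set $U$. Then $N(r,a)$ takes one and the same value for almost all $a\in U$ and for almost all $a\in U\cap\R$.
\end{proposition}

\begin{proof}
We may assume that $U$ is a small disc as in \eqref{reduction}. Fix $a_0\in U$, let $p_0$ be the projection onto $\ker A_0(a_0)$, and put $F=(A_0,p_0)$. As $\e\to0$, the subharmonic functions $\tr\log(F^*F+\e)/|\log\e|$ converge boundedly to $-\dim\ker F(a)$. This limit is non-positive and vanishes at $a_0$. Hence it vanishes almost everywhere, for harmonic measure, on the boundary of any simple polygon in $U$ around $a_0$. It follows that $F(a)$ is injective almost everywhere on every segment in $U$.

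If $F(a)$ is injective, then $p_0$ is injective on $\ker A_0(a)$, so that $N(r,a)\le N(r,a_0)$. Letting $a_0$ run through a minimizing sequence, we see that $N(r,a)=\inf_UN(r,\cdot)$ almost everywhere on every segment.
\end{proof}

\begin{corollary}\label{transport}
Let $r$ be a weight and $I\subset\{|a|<\delta_0\}$ a compact segment. Let $\beta$ be the measure of the set of $\xi$ such that $r(\xi)$ is an exponent of $(\xi,a)$ for some $a\in I$. For every $\e>0$ there are a neighbourhood $U$ of $I$ and a number $N_*$ such that
\[
N(r,a)=N_*+O(\beta+\e)
\]
for almost all $a\in U$ and for almost all $a\in U\cap\R$.
\end{corollary}

\begin{proof}
For small $\eta$, the value $r(\xi)$ is $\eta$-regular along all of $I$, except for $\xi$ in a set of measure at most $\beta+\e$. On that set replace $r$ by the weight in \eqref{pigeon}. The new weight is regular near $I$. Apply Proposition \ref{constant} and \eqref{lipschitz}.
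\end{proof}

Up to a normalization, the function $\Phi$ below is the sum of the decay rates of $S(r,a)$ over $\Theta$, truncated at $r+b$.

\begin{proposition}\label{supermean}
Let $r$ be regular at every point of a closed disc $D$ centred at $0$. Let $\Theta\subset\Xi$ be measurable, let $b>0$, and put
\[
\Phi(a)=\int_0^bN(r+t1_\Theta,a)\,dt .
\]
Then $\Phi(0)$ is at least the mean of $\Phi$ over $D$.
\end{proposition}

\begin{proof}
Let $T_Lw$ be the restriction of $e^{r(\xi)y}w_\xi$ to $\xi\in\Theta$ and $L\le y\le L+1$, in all horoballs, measured in the $H^1$-norm. The maps $T_L$ are uniformly bounded on $\cH_r$. On a small disc as in \eqref{reduction} put
\[
F_L=(A_0,\,T_LJ),\qquad \Phi_L(a)=-\frac1{2L}\tr\log\bigl(F_L(a)^*F_L(a)+e^{-2bL}\bigr).
\]
The $\Phi_L$ are superharmonic and uniformly bounded. We claim that $\Phi_L(a)\to\Phi(a)$ for every $a$ as $L\to\infty$. Granting this, $\Phi$ is measurable and has the super-mean property on all sufficiently small discs near $D$. Its averages over discs of a small radius $\e$ are then superharmonic, are at most $\Phi$, and tend to $\Phi$ in $L^1(D)$ as $\e\to0$. The proposition follows.

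To prove the claim, fix $a$. Let $n_L(t)$ be the dimension of the spectral subspace of $F_L^*F_L$ for $[0,e^{-2tL}]$. Then
\[
\Phi_L(a)=\int_0^bn_L(t)\,dt+O(1/L).
\]
For almost all $t$, the set of $\xi\in\Theta$ at which $r(\xi)+t$ is an exponent is null. By monotonicity it suffices to show, for such $t$ and for $t'<t<t''$, that
\begin{equation}\label{twosided}
\limsup_{L\to\infty} n_L(t'')\le N(r+t1_\Theta,a)\le\liminf_{L\to\infty} n_L(t').
\end{equation}

Let $\e>0$. By increasing $r+t1_\Theta$ on a set of small measure we obtain a regular weight $r_1$ with $N(r_1,a)\ge N(r+t1_\Theta,a)-\e$. For $w\in S(r_1,a)$, estimate \eqref{fredholm} gives
\[
\norm{T_Lw}\ll e^{-tL}\norm{w}_{r_1}\ll e^{-tL}\norm{w}_r .
\]
So $F_L$ has norm $O(e^{-tL})$ on $PS(r_1,a)$. This proves the second inequality in \eqref{twosided}.

For the first, lower $r+t1_\Theta$ to $r$ on a set of small measure. We obtain a regular weight $r_2$ with $N(r_2,a)\le N(r+t1_\Theta,a)+\e$. For $w\in S(r,a)$ let $Q_L(w)$ be the part of $\norm{w}_{r_2}^2$ that comes from $y\le L$. Apply \eqref{fredholm}, for the weight $r_2$, to $w$ cut off between $L$ and $L+1$. This gives
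\begin{equation}\label{cutoff}
Q_L(w)\ll\norm{w}_r^2+e^{2tL}\norm{T_Lw}^2 .
\end{equation}
On $K=S(r,a)\ominus S(r_2,a)$ the bounded forms $Q_L$ increase, and they tend to infinity at every non-zero vector. The associated operators $(1+Q_L)^{-1}$ therefore decrease strongly to $0$, and their traces tend to $0$. By \eqref{cutoff}, for large $L$ there is a subspace $K_L\subset K$ of codimension less than $\e$ on which $\norm{T_Lw}\ge e^{-tL}\norm{w}_r$.

Choose also a subspace $K'$ of $P\cH_r\ominus\ker A_0$, of codimension less than $\e$, on which $A_0$ is bounded below. For $v=v_1+v_2$ with $v_1\in PK_L$ and $v_2\in K'$ we have $\norm{v_2}\ll\norm{A_0v}\le\norm{F_Lv}$, and hence
\[
e^{-tL}\norm{v_1}\le\norm{T_LJv_1}\ll\norm{F_Lv}+\norm{v_2}\ll\norm{F_Lv}.
\]
The constants are independent of $L$. Thus $\norm{F_Lv}\gg e^{-tL}\norm{v}$ on a subspace of codimension at most $N(r_2,a)+2\e$. This proves the first inequality in \eqref{twosided}.
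\end{proof}

\section{Small sets of frequencies}\label{sectionsmall}

Let $B\subset\Xi$ be a union of small closed balls $B_j$, at most one in each torus. Let $s>0$ be a number that is not an exponent of $(\xi,0)$ for any $\xi\in B$. For measurable $\Theta\subset B$ put
\[
R(\Theta)=d-N(s1_\Theta,0).
\]
This is the rank of $1_\Theta\cJ$, where $\cJ$ is the map of Lemma \ref{count} for $a=0$ and the weights $0$ and $s1_B$.

\begin{lemma}\label{invariance}
Let $c=(c_j)$ come from an element of $\Hom(\G,\R)$. If $\Theta+ac\subset B$ for $0\le a\le1$, then $R(\Theta+c)=R(\Theta)$.
\end{lemma}

\begin{proof}
By \eqref{gauge} we have $R(\Theta+ac)=d-N(s1_\Theta,a)$, and by \eqref{lipschitz} this is continuous in $a$. After subdividing we need only consider $I=[0,a_1]$ with $a_1<\delta_0$. Along $I$ the weight $s1_\Theta$ can meet an exponent only where $\xi+ac=0$. These $\xi$ form a null set, since $m\ge2$. Corollary \ref{transport}, with $\beta=0$, shows that $R(\Theta+ac)$ is constant on $I$.
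\end{proof}

\begin{lemma}\label{full}
Assume that $R(B_j)>0$ for each ball $B_j$ of $B$. Then $R(\Theta)>0$ whenever $|\Theta|>0$. For sets $\Theta$ contained in the concentric balls of half the radius,
\[
R(\Theta)\ge(1-o(1))|\Theta|\qquad\text{as }|\Theta|\to0 .
\]
\end{lemma}

\begin{proof}
We identify $L^\infty(\R^m/\Lambda_j^*)$ with the von Neumann algebra of $\Lambda_j$, inside that of $\G$. Then $\rho=\cJ\cJ^*$ is a positive matrix over the von Neumann algebra of $\G$, with blocks indexed by pairs of cusps. Let $\bar\rho$ be obtained by deleting the off-diagonal blocks and keeping, in the $j$-th diagonal block, only the Fourier coefficients in $\Lambda_j$. It is a non-negative matrix-valued function on $B$, and $\tr(1_\Theta\rho)=\tr(1_\Theta\bar\rho)$. So $R(\Theta)=0$ if and only if $\bar\rho$ vanishes almost everywhere on $\Theta$.

By (H2) and Lemma \ref{invariance}, this property is preserved by all translations within $B_j$. Comparing density points, we see that the zero set of $\bar\rho$ in $B_j$ is null or has full measure. Our assumption excludes the second case. This proves the first claim.

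Choose $\phi\in\Hom(\G,\R)$ uniformly at random in a small ball about $0$. The ball is fixed so that $\Theta+c\subset B$ for all the sets $\Theta$ under consideration. By (H2) each $c_j$ has a bounded density. Hence the projection $p=1_{\Theta+c}$ satisfies, as a function on $\Xi$,
\begin{equation}\label{spread}
\mathbb E\,p\ll|\Theta| .
\end{equation}
Let $p_j$ be the part of $p$ in the $j$-th torus. If $i\ne j$ or $\gamma\notin\Lambda_j$, then by (H1) the Fourier supports of $p_i$ and $\gamma p_j\gamma^{-1}$ have only the identity in common. So, with $\norm{\cdot}_2$ the Hilbert--Schmidt norm defined by $\tr$,
\[
\norm{p_i\gamma p_j}_2^2=\tr p_i\,\tr p_j\le|\Theta|^2 .
\]
Given $\e>0$, write $\rho-\bar\rho=\rho'+\rho''$, where $\rho'$ consists of finitely many Fourier terms of $\rho-\bar\rho$ and $\norm{\rho''}_2<\e$. Then $\norm{p\rho'p}_2^2\ll_\e|\Theta|^2$, while \eqref{spread} gives $\mathbb E\norm{p\rho''p}_2^2\ll\e^2|\Theta|$. Therefore
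\begin{equation}\label{pinch}
\mathbb E\norm{p(\rho-\bar\rho)p}_2^2=o(|\Theta|).
\end{equation}

For $\eta>0$ let $Z_\eta=\{\xi\in B:\norm{\bar\rho(\xi)}<\eta\}$, and put $p'=p\,1_{[\eta,\infty)}(\bar\rho)$. By \eqref{spread} we have $\mathbb E\tr p'\ge|\Theta|(1-O(|Z_\eta|))$. Let $p''\le p'$ be the projection onto the kernel of $p'\rho p'$ in the range of $p'$. Then $p''(\bar\rho-\rho)p''\ge\eta p''$, so that $\eta^2\tr p''\le\norm{p(\rho-\bar\rho)p}_2^2$. Finally,
\[
R(\Theta)=R(\Theta+c)\ge\tr p'-\tr p'' .
\]
We take expectations and use \eqref{pinch}. Since $|Z_\eta|\to0$ as $\eta\to0$, the lemma follows.
\end{proof}

\section{Comparing the decay rates}\label{sectionrates}

We first record what Proposition \ref{supermean} says at a crossing of two exponents.

\begin{lemma}\label{crossing}
Fix $\phi$. Suppose that for each small $\delta>0$ we are given a set $\Theta$ of positive measure and a weight $r$, bounded independently of $\delta$. Assume the following as $\delta\to0$, uniformly for $a$ in $D=\{|a|\le\delta\}$.
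\begin{enumerate}
\item For $\xi\in\Theta$, exactly two exponents lie within $4\delta$ of $r(\xi)$. We write the larger as $r(\xi)+f(\xi,a)$. Outside a subset of measure $o(|\Theta|)$, exactly one of the two exceeds $r(\xi)$.
\item The weight $r-4\delta1_\Theta$ can be made regular on $D$ by a bounded change on a set of measure $o(|\Theta|)$.
\item $N(r,a)\ge d-o(|\Theta|)$ for almost all $a\in D$.
\item $N(r-4\delta1_\Theta,0)\le d+o(|\Theta|)$ and $N(r+4\delta1_\Theta,0)\le d-|\Theta|+o(|\Theta|)$.
\end{enumerate}
Then
\begin{equation}\label{excess}
\operatorname*{mean}_{a\in D}\int_\Theta f(\xi,a)\,d\xi-\int_\Theta f(\xi,0)\,d\xi\le o(\delta|\Theta|).
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$ let $v(t,a)=|\{\xi\in\Theta:f(\xi,a)\le t\}|$, and for $t\le0$ let $v(t,a)=0$. By (i), (iii), (iv) and \eqref{lipschitz} we have, for $|t|\le4\delta$ and almost all $a\in D$,
\begin{align*}
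N(r+t1_\Theta,a)&\ge d-v(t,a)-o(|\Theta|),\\
N(r+t1_\Theta,0)&\le d-v(t,0)+o(|\Theta|).
\end{align*}
Moreover
\[
\int_{-4\delta}^{4\delta}v(t,a)\,dt=\int_\Theta\bigl(4\delta-f(\xi,a)\bigr)\,d\xi+o(\delta|\Theta|).
\]
Now apply Proposition \ref{supermean}, with $b=8\delta$, to the regular weight provided by (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Suppose that $E\ne0$. By Lemma \ref{carleman} and unique continuation, a non-zero element of $E$ has, in every horoball, a finite decay rate on a set of fibres of positive measure. That rate is $|k|$ for some $k\in\xi$.

Fix $j$. The hyperplanes $|k|=|k+\kappa|$, with $0\ne\kappa\in\Lambda_j^*$, form a locally finite family and cut $\R^m$ into open convex cells. Order the coset $k+\Lambda_j^*$ by length. The position of $k$ in this order is constant on each cell, and we call it the \emph{index} of the cell. The only cell of index $1$ is the one containing the origin.

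Call a measurable subset of a cell \emph{occupied} if some $w\in E$ has, in some horoball above the $j$-th cusp, decay rate $|k|$ in the fibre $k+\Lambda_j^*$ for all $k$ in a part of it of positive measure. Let $l_j$ be the least index of an occupied cell, and let $\Omega_j$ be such a cell.

Around a point of $\Omega_j$ take a small ball $B$, and choose $s$ between the $l_j$-th and the next length, for all cosets in $B$. By the minimality of $l_j$, a set $\Theta\subset B$ is occupied exactly when $R(\Theta)>0$. By Lemma \ref{full}, either all subsets of $B$ of positive measure are occupied or none is. Since $\Omega_j$ is connected,
\begin{equation}\label{occupied}
\text{every subset of $\Omega_j$ of positive measure is occupied.}
\end{equation}

\emph{Case 1: $l=l_j\ge2$ for some $j$.} The origin is not in the closure of $\Omega_j$, so the hyperplane of some facet separates it from $\Omega_j$. Let this hyperplane be $|k|=|k+\kappa|$. Then $|k|>|k+\kappa|$ on $\Omega_j$. Choose a point $k_0$ in the interior of the facet that lies on no other hyperplane of the family. For $k$ near $k_0$, the vectors $k$ and $k+\kappa$ take the positions $l-1$ and $l$ in some order, and all other lengths in the coset stay away from $|k_0|$. Take $s$ slightly larger than $|k_0|$ and let $B$ be a small ball about $k_0$. By \eqref{occupied} we have $R(B)>0$.

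By (H2) we can choose $\phi$ with $c_j=\kappa/|\kappa|$. Write
\[
k=k_\perp+(\tau-|\kappa|/2)c_j,\qquad k_\perp\cdot\kappa=0 .
\]
Let $\Theta$ be the set where $|\tau|<\delta$ and $k_\perp$ lies in a fixed small ball about $(k_0)_\perp$. Then $|\Theta|\asymp\delta$. Put $r=(|k_\perp|^2+|\kappa|^2/4)^{1/2}$ on $\Theta$ and $r=0$ elsewhere. For $k$ and $k+\kappa$ we have $\mu^2=r^2\mp|\kappa|(\tau+a)+(\tau+a)^2$. So for $|a|\le\delta$ the two exponents near $r$ are
\begin{equation}\label{two}
r\mp\theta\,(\tau+\Re a)+O(\delta^2),\qquad\theta=\theta(k_\perp)=\frac{|\kappa|}{2r},\quad 1\ll\theta\le1 .
\end{equation}

We check the hypotheses of Lemma \ref{crossing}. Condition (i) follows from \eqref{two}. For (ii), the weight $r-4\delta1_\Theta$ is regular over $\Theta$. Off $\Theta$ it is $0$, and by \eqref{zero} it needs to be changed only on balls of radius $O(\delta)$ about the origins. These have measure $O(\delta^m)=o(|\Theta|)$.

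For (iii), let first $a$ be real. For almost all $\xi\in\Theta$ the exponents in $(0,r(\xi)]$ are the first $l-1$ lengths in $\xi+ac$. The minimality of $l$ and \eqref{gauge} give $N(r,a)=d$. A general $a\in D$ is joined to $\Re a$ by a vertical segment. By \eqref{two} and \eqref{zero}, Corollary \ref{transport} applies to this segment with $\beta=O(\delta^2)$. Countably many of the resulting neighbourhoods cover $D$, so $N(r,a)=d+O(\delta^2)$ almost everywhere in $D$.

The first part of (iv) holds because $r-4\delta1_\Theta\ge0$. For the second, note that $N(r+4\delta1_\Theta,0)=d-R(\Theta)$ and use Lemma \ref{full}.

Thus \eqref{excess} holds. However, $f=\theta|\tau+\Re a|+O(\delta^2)$, and
\[
\int_{-\delta}^{\delta}|\tau+\Re a|\,d\tau=\delta^2+(\Re a)^2\qquad(a\in D).
\]
The left side of \eqref{excess} is therefore $\gg\delta^2\asymp\delta|\Theta|$. This is a contradiction.

\emph{Case 2: $l_j=1$ for all $j$.} Let $B$ be a union of small balls about all the origins. Choose $s$ larger than their radii and smaller than all the other lengths in the cosets $\xi\in B$. By \eqref{occupied}, Lemma \ref{full} applies. By (H2) we can choose $\phi$ with $0<|c_j|\le1$ for all $j$. Let $\Theta$ be the union of the balls $|k|<2\delta|c_j|$, so that $|\Theta|\asymp\delta^m$, and let $r=0$.

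The two exponents near $0$ are $\pm f$, where
\[
f(k,a)=\Re\sqrt{(k+ac_j)\cdot(k+ac_j)}\in[0,3\delta].
\]
Conditions (i) and (ii) follow from \eqref{zero}, and no change of the weight is needed. For real $a$ we have $N(0,a)=d$. By \eqref{zero}, Corollary \ref{transport} applies to vertical segments with $\beta=0$, and this gives (iii). Lemma \ref{full} gives the second part of (iv). The first part then follows from
\begin{equation}\label{half}
N(-4\delta1_\Theta,0)-N(4\delta1_\Theta,0)\le|\Theta|,
\end{equation}
which we prove next.

For two solutions of $A_\xi(0)w=0$ the Wronskian $\omega(w,\tilde w)=\langle w',\tilde w\rangle-\langle w,\tilde w'\rangle$ is independent of $y$. It vanishes if the two decay rates have a positive sum. So for $\xi\in\Theta$ it descends to the two-dimensional space $L_{-4\delta}/L_{4\delta}$. It is non-degenerate there. Indeed, by Lemma \ref{fibre}(ii), for large $Y$ the space $L_{-4\delta}$ contains two solutions whose Cauchy data at $Y$ are close to $(e_k,0)$ and $(0,e_k)$. Here $e_k\in\ell^2(\xi)$ is the basis vector of the shortest $k\in\xi$.

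For $w,\tilde w\in S(-4\delta1_\Theta,0)$, Green's formula on $X_Y$, applied to $y^qw$ and $y^q\tilde w$, gives
\[
\sum_{\text{horoballs}}\int\omega(w_\xi,\tilde w_\xi)\,d\xi=0 .
\]
The fibres outside $\Theta$ contribute nothing. Hence the range of the map of Lemma \ref{count}, for the weights $\mp4\delta1_\Theta$, is isotropic for a non-degenerate invariant form on a module of dimension $2|\Theta|$. The operator that represents this form is injective and sends the range into its orthogonal complement. The map therefore has rank at most $|\Theta|$, which is \eqref{half}.

Thus \eqref{excess} holds again. Now $f(k,\cdot)$ is continuous and subharmonic, since away from its branch points it is locally the maximum of two harmonic functions. The branch points have modulus $|k|/|c_j|$. If $|k|<\delta|c_j|$, then $f(k,\cdot)$ is non-negative, has a zero inside $D$, and does not vanish identically. So it is not harmonic in $D$, and its mean over $D$ is strictly greater than $f(k,0)$. The left side of \eqref{excess} is therefore positive. By homogeneity it is a constant multiple of $\delta^{m+1}\asymp\delta|\Theta|$. This is again a contradiction.

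Both cases are impossible, so $E=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may replace $\G$ by any subgroup of finite index. By Selberg's lemma and \cite[Proposition 3.1]{mrs} we may assume that $\G\backslash\Hy^n$ is a manifold whose cusp cross-sections are flat tori. Then (H1) holds, because a non-trivial parabolic element fixes exactly one point at infinity.

The group $\G$ has a subgroup of finite index that embeds in a right-angled Artin group. This is due to Wise \cite{wise} for $n=3$, and to Bergeron, Haglund and Wise \cite{bhw} for non-uniform arithmetic lattices. In such a group every finitely generated abelian subgroup is a retract of a subgroup of finite index \cite{minasyan}. In the arithmetic case see also \cite[Theorem 1.4 and Section 9]{bhw}.

Choose such a subgroup for each $\Lambda_j$, and let $\G'$ be a normal subgroup of finite index in $\G$ that is contained in all of them. Composition with the retractions shows that $\Hom(\G',\R)\to\Hom(\G'\cap\Lambda_j,\R)$ is onto. Since $\G'$ is normal, (H2) holds at every cusp of $\G'$. After rescaling the cusp coordinates, Theorem \ref{general} applies to $X=(\Hy^n,g)$ and $M=\G'\backslash X$.
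\end{proof}

\begin{remark}
The metric need only be conformally hyperbolic in the cusps. Let $\tilde g=e^{2\varphi}g$, where $\varphi$ is smooth and $\G$-invariant, and $\varphi$, $|\nabla\varphi|$ and $\Delta_g\varphi$ are bounded. If $u$ is square integrable and $(-\Delta_{\tilde g}+V)u=\lambda u$, then $e^{q\varphi}u$ is square integrable and is annihilated by
\[
-\Delta_g+e^{-q\varphi}\Delta_g(e^{q\varphi})+e^{2\varphi}(V-\lambda).
\]
This operator has a bounded periodic potential, so $u=0$. Hence both theorems hold for $\tilde g$ as well.
\end{remark}

\end{document}
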